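# Finite multiplicities for $p$-adic spherical and hyperspherical spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a $p$-adic field $F$, and let $H$ be any algebraic subgroup. We prove that every irreducible representation of $G(F)$ has a finite-dimensional space of $H(F)$-invariant functionals if and only if a minimal parabolic subgroup has an open orbit on $G/H$. This proves the finite multiplicity conjecture for $p$-adic spherical pairs, with arbitrary finite-dimensional coefficients and for all Ext groups. We also prove finite multiplicity for the models of Fourier–Jacobi type attached to hyperspherical varieties. There is no restriction on $p$.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$, let $G$ be a connected reductive $F$-group, and let $P$ be a minimal parabolic $F$-subgroup. Representations of $p$-adic groups are smooth and complex. An algebraic $F$-subgroup $H\subset G$ is **$F$-spherical** if $P$ has an open orbit on $G/H$. This is equivalent to finiteness of $P(F)\backslash G(F)/H(F)$, and it holds whenever $G/H$ is spherical over $\bar F$.

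### Previous results

The theorems of Aizenbud–Gourevitch–Rallis–Schiffmann [AGRS] and Sun [Su] give multiplicity one for the basic Bessel and Fourier–Jacobi models. For general pairs multiplicity one fails. What is expected to survive is the following (see [AS] and [YD, §3.2]).

**Finite multiplicity conjecture.** If $H$ is $F$-spherical, then $\operatorname{Hom}_{H(F)}(\pi,\chi)$ is finite-dimensional for every irreducible representation $\pi$ of $G(F)$ and every character $\chi$ of $H(F)$.

Over $\mathbb R$ this is a theorem of Kobayashi and Oshima [KO]. Over $p$-adic fields the best general results known to me are these.

- Delorme [De] proved finiteness for symmetric spaces.
- Sakellaridis and Venkatesh [SV, Theorem 5.1.5] proved it for split $G$ and wavefront $G/H$. This excludes, for example, $\mathrm{SO}_{2n+1}/\mathrm{GL}_n$ for $n\ge2$.
- Dagan [Da] obtained uniform bounds for symmetric spaces in large residue characteristic.
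- Finite generation of Hecke modules and finiteness of Ext groups were deduced from finite multiplicity hypotheses in [AAG], [AGS, Appendix B] and [AS].

Other pairs, and models involving the Weil representation, have been treated one family at a time. See [GGP], or [Ge] for a recent example.

### New results

**Theorem A.** *For any algebraic $F$-subgroup $H\subset G$, the following are equivalent.*

*(a) $H$ is $F$-spherical.*

*(b) $\dim\operatorname{Hom}_{H(F)}(\pi,\mathbb C)<\infty$ for every irreducible representation $\pi$ of $G(F)$.*

*(c) $\dim\operatorname{Ext}^i_{H(F)}(\pi,\sigma)<\infty$ for every $i\ge0$, every $\pi$ of finite length, and every finite-dimensional representation $\sigma$ of $H(F)$.*

*(d) For every finite-dimensional $\sigma$, every Bernstein component of the compact induction $\operatorname{ind}_{H(F)}^{G(F)}\sigma$ is finitely generated.*

Here $G$ need not be split, $H$ need not be reductive, and $\sigma$ may be nontrivial on the unipotent radical of $H$. Applying the theorem to the diagonal $H\subset G\times H$ gives a criterion for branching problems.

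**Corollary.** *Let $H\subset G$ be connected and reductive. Then $\operatorname{Hom}_{H(F)}(\pi,\tau)$ is finite-dimensional for all irreducible $\pi$ and $\tau$ if and only if a minimal parabolic subgroup of $H$ has an open orbit on $G/P$.*

Fourier–Jacobi models have an infinite-dimensional coefficient, so they need a separate statement. Their general form starts from three data:

- a homomorphism $\mathrm{SL}_2\to G$;
- a reductive subgroup $H$ centralizing its image;
- a symplectic representation $S$ of $H$.

These determine a subgroup $R=H\ltimes U_\gamma$, a Weil representation $\omega$ of a cover $\widetilde R$ of $R(F)$, and an affine Hamiltonian $G$-variety $\mathcal M$. The definitions, which allow finite central covers $\widetilde G$ of $G(F)$ and $\widetilde H$ of $H(F)$, are given in §7.

**Theorem B.** *Suppose that $F[\mathcal M]^G$ is Poisson commutative. Then*
$$\dim\operatorname{Hom}_{\widetilde R}(\pi\otimes\omega\otimes\sigma,\mathbb C)<\infty$$
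*for every finitely generated admissible representation $\pi$ of $\widetilde G$ and every finite-dimensional representation $\sigma$ of $\widetilde H$.*

By the structure theorem of Ben-Zvi–Sakellaridis–Venkatesh [BZSV, §3.6], every hyperspherical variety arises from such data. It satisfies the hypothesis by definition. So Theorem B covers every hyperspherical variety whose data are defined over $F$. Sun's models are the case where $G=G_0\times G_0$ for a general linear, unitary or symplectic group $G_0$, $H$ is the diagonal, $\mathrm{SL}_2$ maps trivially, and $S$ is the standard symplectic space. In that case his theorem gives the sharp bound $1$.

The proofs give bounds that are uniform over the irreducible representations in one Bernstein component. I do not prove a bound uniform over all components, which is predicted by the stronger conjecture of Aizenbud and Avni [AA].

### Method

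The main new step is a vanishing theorem for supercuspidal periods, Theorem 3.2. Its proof uses invariant theory to show that a compactly supported function in a supercuspidal representation can always be moved further in a certain direction without raising its level. We then show that the theorem applies to every limit at infinity of conjugates of $\mathfrak h$. Vanishing is an open condition, so supercuspidal representations live on a bounded part of $G(F)/H(F)$. Finite generation follows.

Several ideas are borrowed.

- Lowering the level of a vector by contracting a nilpotent element is due to Howe [Ho]. See [RR] for symmetric spaces.
- The use of invariant differential operators in §3 is suggested by Knop [Kn].
- Section 4 adapts the local structure theorem and polar decomposition of [BLV, KK]. Its limits are infinitesimal versions of the boundary degenerations of [SV].
- The reduction to cuspidal components follows [AAG].
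- The lattices in §7 are modelled on those of Mœglin–Waldspurger [MW].

## 2. Preliminaries

Write $Z$ for the centre and $G'$ for the derived group of $G$. Write $P=M_0U$, and let $A$ be the maximal split torus of $M_0$. It is central in $M_0$, and $M_0(F)/A(F)$ is compact. Lie algebras are denoted by Gothic letters. The adjoint and coadjoint actions are written $gY$ and $g\xi$.

Besides the basic theory of algebraic groups [Bo], we use three known results.

**(K)** Let a reductive $F$-group act linearly on $V$. If all invariant polynomials without constant term vanish at an $F$-point $v$, then $\lambda(t)v\to0$ as $t\to0$ for some $F$-cocharacter $\lambda$ [Ke, Corollary 4.3].

**(O)** The $F$-points of a homogeneous space of a linear algebraic $F$-group form finitely many orbits under the $F$-points of the group [BS]. If $P$ has an open orbit on $G/H$, then only finitely many $P$-orbits contain $F$-points [KZ]. Hence $P(F)\backslash G(F)/H(F)$ is finite. Conversely, if this set is finite, one double coset is open and $H$ is $F$-spherical.

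**(B)** The category of representations of $G(F)$ is the product of its Bernstein components. Finitely generated representations have resolutions by finitely generated projectives. Let $G^+$ be the subgroup generated by the compact subgroups of $G(F)$. For an irreducible supercuspidal $\rho$, the restriction $\rho|_{G^+}$ is semisimple of finite length. Every representation in the component of $\rho$ restricts to a direct sum of constituents of $\rho|_{G^+}$. See [Be].

### Exponentials

Fix a faithful representation of $G$. Let $\mathfrak g_\varepsilon$ be the set of $Y\in\mathfrak g$ whose eigenvalues all have absolute value at most $\varepsilon$. It is open and $G(F)$-invariant. We always take $\varepsilon$ small. Then $\exp:\mathfrak g_\varepsilon\to G(F)$ is continuous and equivariant. For any algebraic subgroup $H$ and any $Y\in\mathfrak h\cap\mathfrak g_\varepsilon$, the element $\exp Y$ lies in a compact subgroup of $H(F)$.

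Let $\mathcal O$ be the ring of integers, and let $\psi$ be a character of $F$ of conductor $\mathcal O$. For an $\mathcal O$-lattice $L\subset\mathfrak g$, put $L^*=\{\xi\in\mathfrak g^*:\xi(L)\subset\mathcal O\}$. For any subspace $\mathfrak s\subset\mathfrak g$,
$$\psi(\xi(\mathfrak s\cap L))=1\iff \xi\in\mathfrak s^\perp+L^*.\tag{2.1}$$

Call $L$ *small* if $L\subset\mathfrak g_\varepsilon$ and $\exp L$ is a compact open subgroup. For any $L$, the lattice $p^nL$ is small for large $n$. For small $L$, a vector $w$ in a representation $\pi$ has **type $(L,\xi)$** if
$$\pi(\exp Y)w=\psi(\xi(Y))w\qquad(Y\in L).$$
The type depends only on $\xi+L^*$. We use the following elementary facts.

- If $w$ has type $(L,\xi)$, then $\pi(g)w$ has type $(gL,g\xi)$.
- If $w$ has type $(L,\xi)$ and $\xi+L^*\subset L_1^*$, then $\exp L_1$ fixes $w$.
- Given $L$ and $c\geq 0$, for large $n$ the logarithm identifies the group $\exp(p^{n-c}L)/\exp(p^nL)$ with $p^{n-c}L/p^nL$. Hence the space of $\exp(p^nL)$-fixed vectors is spanned by vectors of types $(p^{n-c}L,p^{-n}\xi)$ with $\xi\in L^*$.

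Choose homogeneous generators $I_j$ of positive degree for $F[\mathfrak g^*]^G$, and put $\Delta(\xi)=\max_j|I_j(\xi)|$. Thus $\Delta(\xi)=0$ exactly when $\xi$ is nilpotent.

**Lemma 2.1** (Howe). *Fix a lattice $L$, a small lattice $L_0$, and $\delta>0$. For every sufficiently large $c$ there is $n_0$ with the following property. Suppose that $\pi$ is generated by its $\exp L_0$-fixed vectors and contains a nonzero vector of type $(p^{n-c}L,p^{-n}\xi)$, where $n\ge n_0$ and $\xi\in L^*$. Then $\Delta(\xi)\le\delta$.*

*Proof.* The projector onto this type is nonzero on some translate $\pi(g)w_0$ of an $\exp L_0$-fixed vector. So $\psi(p^{-n}\xi(Y))=1$ for $Y\in p^{n-c}L\cap gL_0$. By lattice duality,
$$\xi\equiv p^ng\xi'\pmod{p^cL^*}\quad\text{for some }\xi'\in L_0^*.$$
Take $c$ so large that each $I_j$ varies by at most $\delta$ on the cosets of $p^cL^*$ in $L^*$. Then take $n$ so large that $\Delta\le\delta$ on $p^nL_0^*$. Invariance of the $I_j$ and the ultrametric inequality give the claim. ∎

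## 3. A vanishing theorem for supercuspidal representations

For a subspace $\mathfrak s\subset\mathfrak g$ and a linear form $\eta$ on $\mathfrak s$, put
$$\pi(\mathfrak s,\eta)=\operatorname{span}\{\psi(\eta(Y))\,\pi(\exp Y)w-w:\ Y\in\mathfrak s\cap\mathfrak g_\varepsilon,\ w\in\pi\}.$$
The results of this section hold for every small $\varepsilon>0$.

**Proposition 3.1.** *Suppose $G$ is semisimple. Let $V$ be an algebraic representation of $G$, let $0\ne v\in V$, and let $\mathfrak s\subset\mathfrak g$ be a subspace with $\mathfrak sv=0$. Suppose that every invariant polynomial on $V\times\mathfrak g^*$ which is homogeneous of positive degree in $V$ vanishes on $\{v\}\times\mathfrak s^\perp$. Then $\pi(\mathfrak s,0)=\pi$ for every irreducible supercuspidal $\pi$.*

*Proof.* Let $J$ be the closed subgroup generated by $\exp(\mathfrak s\cap\mathfrak g_\varepsilon)$. It fixes $v$. It is unimodular, because it is topologically generated by compact subgroups. The space of coinvariants is $\pi_J=\pi/\pi(\mathfrak s,0)$.

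Suppose $\pi_J\neq0$. The space of matrix coefficients $\pi^\vee\otimes\pi$ is a direct summand of the bimodule $C_c^\infty(G(F))$. Taking right $J$-coinvariants embeds $\pi^\vee\otimes\pi_J$ in $C_c^\infty(G(F)/J)$. So $C_c^\infty(G(F)/J)$ has an irreducible admissible subrepresentation $\tau$.

Choose lattices $\Lambda\subset V$ and $L\subset\mathfrak g$, and put $\|u\|=\inf\{|t|:u\in t\Lambda\}$. Let $C\subset\Lambda\times L^*$ be the compact set on which all invariants of positive $V$-degree vanish. By (K), each $(u,\xi)\in C$ with $\Delta(\xi)=0$ is moved into the open set $p\Lambda\times L^*$ by an element of $G(F)$. By compactness there are $\delta>0$ and a finite set $\Gamma\subset G(F)$ such that
$$(u,\xi)\in C,\ \Delta(\xi)\le\delta\quad\Longrightarrow\quad (ru,r\xi)\in p\Lambda\times L^*\ \text{ for some }r\in\Gamma.\tag{3.1}$$

Choose $c$ large enough for Lemma 2.1 applied to $\tau$, and so that $rp^cL^*\subset L^*$ for all $r\in\Gamma$. Then fix a large $n$ and put $K=\exp(p^nL)$.

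The space $\tau^K$ is nonzero and finite-dimensional, so the union of the supports of its elements is compact. Choose a point $x=gJ$ of this union at which $\|gv\|$ is minimal. There is $\varphi\in\tau^K$ with $\varphi(x)\ne0$ that has a type $(p^{n-c}L,p^{-n}\xi)$ with $\xi\in L^*$.

For $Y\in g\mathfrak s\cap p^{n-c}L$, the element $\exp Y$ fixes $x$, and hence $\psi(p^{-n}\xi(Y))=1$. By (2.1) we may change $\xi$ modulo $p^cL^*$ so that $\xi\in g\mathfrak s^\perp$. Choose $t\in F^\times$ with $\|tgv\|=1$. Then $(tgv,\xi)\in C$ by hypothesis, and $\Delta(\xi)\le\delta$ by Lemma 2.1. So (3.1) gives $r\in\Gamma$ with
$$\|rgv\|<\|gv\|,\qquad r(\xi+p^cL^*)\subset L^*.$$
The second relation shows that $\tau(r)\varphi$ is $K$-fixed. This function is nonzero at $rx$, so the first relation contradicts the choice of $x$. ∎

Now let $G$ be reductive again.

**Theorem 3.2.** *Let $N\subset G$ be a connected $F$-subgroup with $\mathfrak n+\mathfrak p=\mathfrak g$, and put $D=[N,N]$. Suppose there is an $F$-cocharacter $\lambda$ of $N\cap P\cap G'$ whose image is not contained in $D$. Then $\pi(\mathfrak d,0)=\pi$ for every irreducible supercuspidal representation $\pi$ of $G(F)$.*

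*Proof.* We first show that $\lambda$ acts on $E^D$ with a single weight, for every irreducible algebraic representation $E$ of $G$ over $\bar F$.

The group $N$ acts on $E^D$ through the commutative group $N/D$. So every nonzero $\lambda$-weight space of $E^D$ contains an $N$-eigenvector $e$. Since $PN$ is dense in $G$, the orbit $Pe$ spans $E$. Thus $e$ has nonzero image in $E/\mathfrak uE$. This quotient is an irreducible representation of $P/U$, and the image of $\lambda$ in $P/U$ is central. So the weight of $e$ depends only on $E$, as claimed.

The group $D$ has no nontrivial algebraic characters, so $G/D$ is quasi-affine by Chevalley's theorem. Let $G$ act on $F[G]$ by right translation. Since $F[G]^D$ separates the points of $G/D$, it contains a vector $v\ne0$ of some $\lambda$-weight $k\ne0$. Let $V$ be the finite-dimensional representation generated by $v$.

Let $I$ be a $G'$-invariant polynomial on $V\times\mathfrak g'^*$ of bidegree $(a,b)$ with $a>0$. Then $I(v,\cdot)\in\operatorname{Sym}^b\mathfrak g'$ is $D$-invariant and has $\lambda$-weight $ak\ne0$. The same holds for its symmetrization $\Theta$ in the enveloping algebra $\mathcal U(\mathfrak g)$. The operator $\Theta$ preserves each $E^D$ and shifts $\lambda$-weights by $ak$. It therefore kills each $E^D$, and so it kills $F[G]^D$.

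The quotient $\mathcal U(\mathfrak g)/\mathcal U(\mathfrak g)\mathfrak d$ is the space of algebraic distributions at the base point of $G/D$. Regular functions on a quasi-affine variety realize all jets at a point. Hence $\Theta\in\mathcal U(\mathfrak g)\mathfrak d$. Taking symbols, we find that $I(v,\cdot)$ vanishes on $\mathfrak d^\perp$.

Finally, $\pi|_{G'(F)}$ is a finite sum of irreducible supercuspidal representations, because $Z(F)G'(F)$ has finite index in $G(F)$. Apply Proposition 3.1 to each summand, with $\mathfrak s=\mathfrak d\subset\mathfrak g'$. ∎

## 4. Stabilizers at infinity

For $x\in X=G/H$, let $H_x$ denote its stabilizer.

**Proposition 4.1.** *Suppose $X$ is quasi-affine and has an open $P$-orbit $X^\circ$. Every sequence in $X(F)$ has a subsequence of the form $x_n=k_na_ns$, where $k_n$ converges in $G(F)$, $a_n\in A(F)$ and $s\in X^\circ(F)$, such that $a_n\mathfrak h_s$ converges in the Grassmannian to a subalgebra $\mathfrak h_\infty$ satisfying*
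$$\mathfrak h_\infty+\mathfrak p=\mathfrak g,\qquad \mathfrak h_\infty\cap\mathfrak a\subset\mathfrak h_s.$$

*Proof.* We pass to subsequences freely.

**Step 1: coordinates.** A finite direct sum of $F$-irreducible submodules $V_i^*\subset F[X]$ gives an equivariant map $X\to V=\bigoplus V_i$. Let $q_i:V_i\to V_i/\mathfrak uV_i$ be the projection, and put $q=\bigoplus q_i$. The torus $A$ acts on $V_i/\mathfrak uV_i$ by one character $\kappa_i$, the lowest $A$-weight of $V_i$. The coordinates of $q$ span the $U$-invariants in $V^*$.

Since $X$ is quasi-affine, $F(X)^U$ is the fraction field of $F[X]^U$. By Rosenlicht's theorem, this field separates generic $U$-orbits. So we can choose $V$ large enough that $X$ is embedded in $V$ and
$$\ker q\cap T_xX=\mathfrak ux\tag{4.1}$$
for generic $x$. By $P$-equivariance, (4.1) holds on all of $X^\circ$.

Let $T$ be the torus that scales the summands $V_i$ separately. It commutes with $G$. No component of a point of $X$ is zero. So we may choose $t_n\in T(F)$ such that $t_nx_n$ converges to a vector $y$ with all components $y_i\ne0$.

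After translating the whole sequence by one element of $G(F)$, we may assume that every $x_n$ lies in $X^\circ$ and every $q_i(y_i)$ is nonzero. Indeed, each of these countably many conditions excludes a subset of $G(F)$ of measure zero.

**Step 2: a slice.** Apply (K) to the anisotropic part of $M_0$, which has no nontrivial $F$-cocharacter. It gives a homogeneous $M_0$-eigenpolynomial $f_i$ on $V_i/\mathfrak uV_i$, of degree $d_i>0$, which is nonzero at $q_i(y_i)$. Put $f=\prod_i f_i\circ q_i$. This is a $P$-eigenfunction. It is nonzero at $y$, hence at $x_n$ for large $n$, and hence on $X^\circ$.

Let $Q\supset P$ be the stabilizer of the line $Ff$, with Levi decomposition $Q=MQ_u$ and $M\supset M_0$. Define a character $\kappa$ of $Q$ by $f(gv)=\kappa(g)f(v)$. Then $\kappa|_A=\sum d_i\kappa_i$. On the set where $f\ne0$, define a map to $\mathfrak g^*$ by
$$\nu(v)(Y)=df_v(Yv)/f(v).$$
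It is $Q$-equivariant and $T$-invariant. Its values lie in the affine space of linear forms extending $d\kappa$.

Let $\nu_0$ be the extension of $d\kappa$ that vanishes on the nilradical opposite to $\mathfrak q_u$. Since $Q$ is the stabilizer of a highest weight line, the stabilizer of $\nu_0$ in $G$ is $M$. Orbits of unipotent groups in affine varieties are closed. By dimension, $Q_u$ therefore acts simply transitively on this affine space.

Put $\Sigma=\{x\in X^\circ:\nu(x)=\nu_0\}$. Then $X^\circ\simeq Q_u\times\Sigma$, and $\Sigma$ is a single $(P\cap M)$-orbit. Write $x_n=u_ns_n$ accordingly. Since $\nu(x_n)=\nu(t_nx_n)\to\nu(y)$, the sequence $u_n$ converges.

We also have
$$s\in\Sigma,\quad Y\in\mathfrak m,\quad q(Ys)=0\quad\Longrightarrow\quad Ys\in(\mathfrak u\cap\mathfrak m)s.\tag{4.2}$$
Indeed, (4.1) gives $Ys=Y's+Y''s$ with $Y'\in\mathfrak q_u$ and $Y''\in\mathfrak u\cap\mathfrak m$. Applying $d\nu$ gives $Y'\nu_0=0$, so $Y'=0$.

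**Step 3: $U\cap M$ acts trivially on $\Sigma$.** Let $M_1$ be the product of the isotropic $F$-simple factors of $M$. It is generated by the relative root groups of $M$ and contains $U\cap M$.

The character $\kappa$ is trivial on $M_1$, and the $\kappa_i$ are antidominant. So each $\kappa_i$ is orthogonal to the relative roots $\alpha$ of $M$. Neither of $\kappa_i\pm\alpha$ is a weight of $V_i$, because a reflection exchanges them and one is lower than $\kappa_i$. Hence $q$ is $M_1$-invariant.

Let $s\in\Sigma$. By (4.2), $(U\cap M)s$ is open in $M_1s$. It is also closed, so the two orbits are equal.

Let $s'$ be the component of $s$ in a nontrivial irreducible $M_1$-summand $V'$ of $V\otimes\bar F$. The image of $M_1s'$ in $V'/(\mathfrak u\cap\mathfrak m)V'$ is a single point. The group $A\cap M_1$ acts on this quotient by a nontrivial character, so that point is $0$. Thus $M_1s'$ spans a proper submodule of $V'$, and $s'=0$. So $M_1$ fixes $s$.

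It follows that $\Sigma$ is a single $M_0$-orbit. By (4.2), it also follows that
$$s\in\Sigma,\quad Y\in\mathfrak m_0,\quad Yq(s)=0\quad\Longrightarrow\quad Ys=0.\tag{4.3}$$

**Step 4: the limit.** By (O) and compactness of $M_0(F)/A(F)$, we may write $x_n=k_na_ns$ with $s\in\Sigma(F)$ fixed and $k_n$ convergent in $P(F)$. We may also assume that $a_n\mathfrak h_s$ converges to some $\mathfrak h_\infty$.

Put $v_n=t_na_ns$. Its annihilator in $\mathfrak g$ is $a_n\mathfrak h_s$. The sequence $v_n$ converges to a point $v_\infty\in P(F)y$. We have $f(v_\infty)\ne0$ and $\nu(v_\infty)=\nu_0$. Each component of $q(v_\infty)$ is a nonzero multiple of the corresponding component of $q(s)$.

Put $\mathfrak b=\mathfrak q_u\oplus\mathfrak m_0$. Since $X^\circ$ is a single $Q_uM_0$-orbit, $\mathfrak gv_n=\mathfrak bv_n$. Let $\mathfrak b_0$ be the annihilator of $v_\infty$ in $\mathfrak b$. If $Y\in\mathfrak b_0$, applying $d\nu$ shows that $Y\in\mathfrak m_0$. Applying $q$ and (4.3) then shows that $Ys=0$. Thus $\mathfrak b_0\subset\mathfrak m_0\cap\mathfrak h_s$, and $\mathfrak b_0$ kills every $v_n$.

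Choose a complement $\mathfrak b_1$ to $\mathfrak b_0$ in $\mathfrak b$. Given $Y\in\mathfrak g$, there are $Y_n\in\mathfrak b_1$ with $Yv_n=Y_nv_n$. The $Y_n$ are bounded, because evaluation at $v_\infty$ is injective on $\mathfrak b_1$. Passing to a limit in $Y-Y_n\in a_n\mathfrak h_s$ gives $Y\in\mathfrak b_1+\mathfrak h_\infty$. This proves $\mathfrak h_\infty+\mathfrak p=\mathfrak g$.

Finally, $\mathfrak h_\infty$ kills $v_\infty$, so $\mathfrak h_\infty\cap\mathfrak a\subset\mathfrak b_0\subset\mathfrak h_s$. ∎

## 5. Uniformly bounded support

**Lemma 5.1.** *Let $H$ be connected and let $\sigma$ be a finite-dimensional representation of $H(F)$. For small $\varepsilon$, there are a basis $e_j$ of $\sigma$ and $H$-invariant forms $\eta_j\in\mathfrak h^*$ such that*
$$\sigma(\exp Y)e_j=\psi(\eta_j(Y))e_j\qquad(Y\in\mathfrak h\cap\mathfrak g_\varepsilon).$$

*Proof.* Write $H=H_r\ltimes H_u$ with $H_r$ reductive and $H_u$ unipotent. The group $H_u(F)$ is an increasing union of compact groups, so it acts semisimply. It is nilpotent and divisible, so the Zariski closure of its image is nilpotent and connected. By the Lie–Kolchin theorem, it acts by a sum of characters. These have the form $u\mapsto\psi(\eta(\log u))$.

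The finitely many forms $\eta$ that occur are permuted by $H(F)$, so the connected group $H$ fixes each of them. Thus $\eta\circ\log$ extends to a homomorphism $\alpha:H\to\mathbb G_a$ that is trivial on $H_r$. The corresponding summand of $\sigma$ is $(\psi\circ\alpha)\otimes\sigma_r$ for a representation $\sigma_r$ of $H_r(F)$.

The projection $\mathfrak h\to\mathfrak h_r$ preserves eigenvalues. So it remains to see that the open normal subgroup $\ker\sigma_r$ contains $\exp Y$ for all $Y\in\mathfrak h_r\cap\mathfrak g_\varepsilon$, when $\varepsilon$ is small. The nilpotent part of $Y$ has conjugates arbitrarily close to $0$. The semisimple part is conjugate into one of finitely many Cartan subalgebras, and in each of these an element with small eigenvalues is close to $0$. The claim follows. ∎

Let $H^+$ denote the subgroup generated by the compact subgroups of $H(F)$.

**Theorem 5.2.** *Let $H$ be $F$-spherical and let $\sigma$ be a finite-dimensional representation of $H(F)$. Let $\pi$ be irreducible supercuspidal and $w\in\pi$. There is a compact set $\Omega\subset G(F)$ such that $\pi(g^{-1})w\otimes\sigma$ has zero image in $(\pi\otimes\sigma)_{H^+}$ whenever $g\notin\Omega Z(F)H(F)$.*

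*Proof.* We may assume that $H$ is connected. We may also assume that $X=G/H$ is quasi-affine. Indeed, $H$ is the stabilizer of a line $Fv$ in a representation of $G$. Replace $G$ by $G\times\mathbb G_m$, with $\mathbb G_m$ acting by scalars. Replace $H$ by the stabilizer of $v$, which is $F$-spherical and projects isomorphically onto $H$. Extend $\pi$ trivially. The statement for the new pair implies the statement for the old one.

Fix $\varepsilon$ as in Lemma 5.1, and suppose the theorem fails. For an invariant form $\eta\in\mathfrak h^*$ and a point $x=gH$, put $\eta_x=g\eta\in\mathfrak h_x^*$. Then there are a form $\eta=\eta_j$ and a sequence $x_n\in G(F)/H(F)$, tending to infinity modulo $Z(F)$, such that $w\notin\pi(\mathfrak h_{x_n},\eta_{x_n})$.

Write $x_n=k_na_ns$ as in Proposition 4.1. The vector $\pi(k_n^{-1})w$ is eventually constant, and we rename it $w$. With $(\mathfrak h_n,\eta_n)=a_n(\mathfrak h_s,\eta_s)$, we have
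$$w\notin\pi(\mathfrak h_n,\eta_n)\quad\text{for all large }n.\tag{5.1}$$
Moreover, $a_n$ is unbounded modulo $(A\cap Z)(F)\,(A\cap H_s)(F)$.

**The forms converge.** Let $L$ be a small lattice such that $\exp L$ fixes $w$. By (5.1), $\psi\circ\eta_n$ is trivial on $\mathfrak h_n\cap L$. So $\eta_n$ extends to some $\xi_n\in L^*$, and we may assume that $\xi_n\to\xi_\infty$. Let $z\subset\mathfrak g^*$ be the affine space of extensions of $\eta_s$. Then
$$a_nz=\xi_n+\mathfrak h_n^\perp\ \longrightarrow\ z_\infty:=\xi_\infty+\mathfrak h_\infty^\perp.$$
Here we regard affine subspaces of $\mathfrak g^*$ as points of a Grassmannian of $\mathfrak g^*\oplus F$.

**The limit has an extra symmetry.** Consider the $A$-weights that occur in the Plücker vector of $z_\infty$. For any two of them, $\chi$ and $\chi'$, the ratio $\chi(a_n)/\chi'(a_n)$ converges in $F^\times$. The common kernel of these ratios is the stabilizer $A_\infty$ of $z_\infty$ in $A$. Hence $a_n$ is bounded modulo $A_\infty(F)$.

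The groups $A\cap Z$ and $A\cap H_s$ fix every $a_nz$, so they lie in $A_\infty$. It follows that
$$\mathfrak a_\infty\supsetneq(\mathfrak a\cap\mathfrak z)+(\mathfrak a\cap\mathfrak h_s).$$
Since $\mathfrak a_\infty=(\mathfrak a\cap\mathfrak z)\oplus(\mathfrak a_\infty\cap\mathfrak g')$, there is a cocharacter $\lambda$ of $A_\infty\cap G'$ whose tangent vector $d\lambda$ is not in $\mathfrak h_s$. By Proposition 4.1, $d\lambda\notin\mathfrak h_\infty$.

The form $\xi_\infty$ vanishes on $[\mathfrak h_\infty,\mathfrak h_\infty]$, by passage to the limit. The cocharacter $\lambda$ normalizes $\mathfrak h_\infty$ and fixes $\xi_\infty|_{\mathfrak h_\infty}$. So $\mathfrak n_0=\mathfrak h_\infty+F\,d\lambda$ is a Lie algebra with
$$[\mathfrak n_0,\mathfrak n_0]\subset\mathfrak h_\infty\cap\ker\xi_\infty.$$
Let $N$ be the smallest algebraic subgroup whose Lie algebra contains $\mathfrak n_0$. It is connected, and $[N,N]$ has Lie algebra $[\mathfrak n_0,\mathfrak n_0]$ [Bo, 7.8–7.9]. Thus the image of $\lambda$ is not contained in $[N,N]$. Also $\mathfrak n+\mathfrak p=\mathfrak g$ by Proposition 4.1.

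**Conclusion.** Theorem 3.2 now gives a finite expression
$$w=\sum_i\big(\pi(\exp Y_i)w_i-w_i\big),\qquad Y_i\in\mathfrak h_\infty\cap\mathfrak g_\varepsilon,\quad \xi_\infty(Y_i)=0.$$
Choose $Y_{i,n}\in\mathfrak h_n$ tending to $Y_i$. For large $n$ we have
$$Y_{i,n}\in\mathfrak g_\varepsilon,\qquad \psi(\xi_n(Y_{i,n}))=1,\qquad \pi(\exp Y_{i,n})w_i=\pi(\exp Y_i)w_i,$$
the last by smoothness of $w_i$. Hence $w\in\pi(\mathfrak h_n,\eta_n)$, contradicting (5.1). ∎

## 6. Proof of Theorem A

### (a) implies (d): cuspidal components

Realize $\mathcal S=\operatorname{ind}_{H(F)}^{G(F)}\sigma$ on functions with $\varphi(gh)=\sigma(h)^{-1}\varphi(g)$. Let $\rho$ be irreducible supercuspidal, and put $\pi=\rho^\vee$. Choose a compact open subgroup $K$ such that every constituent of $\rho|_{G^+}$ has a nonzero $K$-fixed vector. Choose one compact set $\Omega=K\Omega$ that works in Theorem 5.2 for a basis of $\pi^K$.

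Let $\mathcal S'$ be the subrepresentation generated by the finite-dimensional space of $K$-fixed functions supported in $\Omega H(F)$. It contains all $K$-fixed functions supported in $\Omega Z(F)H(F)$. It suffices to show that $\mathcal S/\mathcal S'$ has zero $\rho$-component.

Suppose not. By (B), there is a $G^+$-map $T:\mathcal S\to\rho$ which kills $\mathcal S'$ and is nonzero on $\mathcal S^K$. So $\langle T\varphi,w\rangle\ne0$ for some $w\in\pi^K$ and some $\varphi\in\mathcal S^K$ supported on a single double coset $KgH(F)$, with $g\notin\Omega Z(F)H(F)$.

Translate by $g^{-1}$, using that $G^+$ is normal, and apply Frobenius reciprocity on the open orbit $G^+/(G^+\cap H(F))$. This shows that $\langle T\varphi,w\rangle$ is a multiple of
$$\ell\big(\pi(g^{-1})w\otimes\varphi(g)\big),$$
where $\ell$ is a functional on $\pi\otimes\sigma$ that transforms under $G^+\cap H(F)$ by a modulus character. Such a character is trivial on $H^+$. So this value is zero by Theorem 5.2, a contradiction.

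Thus every cuspidal component of $\mathcal S$ is finitely generated, for every $F$-spherical pair.

### (a) implies (d): all components

Let $Q=MQ_u$ be a parabolic subgroup containing $P$. By (O), $Q(F)$ has finitely many orbits on $G(F)/H(F)$. As in the geometric lemma [BZ, §5], the Jacquet module $r_Q\mathcal S$ has a finite filtration with one quotient for each orbit. For the orbit of $x$, this quotient is
$$\operatorname{ind}_{\bar H_x(F)}^{M(F)}\bar\sigma_x.$$
Here $\bar H_x$ is the image of $Q\cap H_x$ in $M$. The map onto it is surjective on $F$-points, since its kernel is unipotent. The representation $\bar\sigma_x$ is a character twist of the $(Q_u\cap H_x)(F)$-coinvariants of a conjugate of $\sigma$, so it is finite-dimensional.

The set $(P\cap M)(F)\backslash M(F)/\bar H_x(F)$ is the set of $P(F)$-orbits in $Q(F)x$, which is finite. So $\bar H_x$ is $F$-spherical in $M$. By the cuspidal case, every cuspidal component of $r_Q\mathcal S$ is finitely generated.

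Fix a Bernstein component $\mathfrak B$ of $G(F)$. There are finitely many pairs $(Q,\mathfrak C)$, with $Q\supset P$ and $\mathfrak C$ a cuspidal component of $M(F)$, that give rise to $\mathfrak B$. For each pair, lift a finite set of generators of $(r_Q\mathcal S)_{\mathfrak C}$ to $\mathcal S$. Let $\mathcal S''$ be the subrepresentation generated by all these lifts.

Then $(r_Q(\mathcal S/\mathcal S''))_{\mathfrak C}=0$ for every pair. By exactness of $r_Q$, the quotient $\mathcal S/\mathcal S''$ has no irreducible subquotient in $\mathfrak B$. Hence $\mathcal S_{\mathfrak B}=\mathcal S''_{\mathfrak B}$ is finitely generated.

### (d) implies (c), and (c) implies (b)

Frobenius reciprocity and duality give
$$\operatorname{Ext}^i_{H(F)}(\pi,\sigma)\simeq\operatorname{Ext}^i_{G(F)}\big(\operatorname{ind}_{H(F)}^{G(F)}(\sigma^\vee\otimes\delta_H),\ \pi^\vee\big)$$
for a modulus character $\delta_H$. Only finitely many Bernstein components contribute. By (d) and (B), their sum has a resolution by finitely generated projectives. Since $\pi^\vee$ is admissible, applying $\operatorname{Hom}(-,\pi^\vee)$ gives a complex of finite-dimensional spaces. This proves (c), of which (b) is a special case.

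For fixed $i$ and $\sigma$, the resulting bound is uniform over the irreducible $\pi$ in one component. This is because $\dim\pi^K$ is bounded for each $K$, by Bernstein's uniform admissibility theorem.

### (b) implies (a)

Suppose $H$ has no open orbit on $G/P$. By Rosenlicht's theorem, $G/P$ carries a nonconstant $H$-invariant rational function defined over $F$. Taking preimages of disjoint open subsets of $F$, we obtain infinitely many disjoint nonempty open $H(F)$-invariant subsets of $(G/P)(F)$.

Integration over these subsets gives infinitely many independent $H(F)$-invariant functionals on the space of smooth measures on $(G/P)(F)$. That space is a principal series representation, so it has finite length. One of its irreducible subquotients therefore violates (b). ∎

## 7. Models of Fourier–Jacobi type

### The data

Identify $\mathfrak g^*$ with $\mathfrak g$ by a nondegenerate invariant form. A homomorphism $\mathrm{SL}_2\to G$, possibly trivial, gives a cocharacter $\gamma$, a grading $\mathfrak g=\bigoplus\mathfrak g_j$, and nilpotent elements $e\in\mathfrak g_2$ and $f\in\mathfrak g_{-2}$. We regard $f$ as a linear form. Let $H$ be a reductive subgroup centralizing $\mathrm{SL}_2$, and let $S$ be a symplectic representation of $H$. Put
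$$U_\gamma=\exp\mathfrak g_{\ge1},\qquad R=H\ltimes U_\gamma,\qquad W=\mathfrak g_1\oplus S,$$
where $\mathfrak g_1$ has the symplectic form $\langle Y,Y'\rangle=-f([Y,Y'])$.

Write $Y_j$ for the graded components of $Y$. The map $Y\mapsto(Y_1,-f(Y))$ is a homomorphism from $\mathfrak g_{\ge1}$ to the Heisenberg algebra $W\oplus F$. It gives a homomorphism $R\to\operatorname{Sp}(W)\ltimes\operatorname{Heis}(W)$. Thus $R$ acts on $W$ by affine maps: $H$ acts linearly, and $\exp Y\in U_\gamma$ translates by $Y_1$. The moment map $\mu:W\to\mathfrak r^*$ is
$$\mu(y)(Y)=\tfrac12\langle Y_0y,y\rangle+\langle Y_1,y\rangle-f(Y).$$
Put
$$\mathcal Z=\{(\xi,y)\in\mathfrak g^*\times W:\ \xi|_{\mathfrak r}+\mu(y)=0\},\qquad \mathcal M=G\times^R\mathcal Z.$$
The variety $\mathcal M$ is the Hamiltonian reduction of $T^*G\times W$ by $R$. It is symplectic, and up to sign its moment map is $\Phi[g,\xi,y]=g\xi$.

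The action map $U_\gamma\times(f+\mathfrak g^e)\to f+\mathfrak g_{\ge-1}$ is an isomorphism [GG, Lemma 2.1]. Hence $\mathcal Z\simeq U_\gamma\times\mathcal Z_0$, where
$$\mathcal Z_0=\{(f+\zeta,y):\ \zeta\in\mathfrak g^e,\ y\in S,\ \zeta|_{\mathfrak h}+\mu(y)|_{\mathfrak h}=0\}.$$
Choose an $H$-equivariant section of the surjection $\mathfrak g^e\cap\mathfrak g_0\to\mathfrak h^*$. It identifies $\mathcal Z_0$ with the $H$-module $(\mathfrak g^e\cap\mathfrak h^\perp)\oplus S$, with origin $z_0=(f,0)$. In particular, $\mathcal M=G\times^H\mathcal Z_0$ is affine.

Define an action of $\mathbb G_m$ by
$$t\star(\xi,y)=(t^2\gamma(t)\xi,\ ty).$$
It preserves $\mathcal Z$, and it acts on the vector space $\mathcal Z_0$ with positive weights. It extends to $\mathcal M$ by $t\star[g,z]=[g\gamma(t)^{-1},t\star z]$. This action commutes with $G$, and $\Phi$ has weight $2$.

Let $\widetilde G$ and $\widetilde H$ be finite central topological extensions of $G(F)$ and $H(F)$, equipped with continuous homomorphisms $\widetilde H\to\widetilde G$ and $\widetilde H\to\operatorname{Mp}(W)$ lifting the given ones. The group $U_\gamma(F)$ lifts canonically to $\widetilde G$. Put $\widetilde R=\widetilde H\ltimes U_\gamma(F)$. Let $\omega$ be the Weil representation of $\operatorname{Mp}(W)\ltimes\operatorname{Heis}(W)$ with central character $\psi$, pulled back to $\widetilde R$.

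In each cover, define $\exp Y$ as the $d$-th power of any lift of $\exp(Y/d)$, where $d$ is a common multiple of the covering degrees. This map is equivariant and compatible with our homomorphisms. It agrees with a group splitting on all sufficiently small lattices, and hence on their conjugates. So the facts about types in §2, including Lemma 2.1, hold for $\widetilde G$ with the same proofs.

### The geometric input

**Lemma 7.1.** *Suppose $F[\mathcal M]^G$ is Poisson commutative. If $z=(\xi,y)\in\mathcal Z(F)$ and $\xi$ is nilpotent, then $z_0$ lies in the closure of $R(F)z$.*

*Proof.* We may assume that $z\in\mathcal Z_0(F)$. By (K), it suffices to show that $b(z)=0$ for every $b\in F[\mathcal Z_0]^H=F[\mathcal M]^G$ of $\star$-weight $k>0$.

Work over $\bar F$. Let $m$ be a point of the closed orbit in the closure of $G[1,z]$. Then $b(m)=b(z)$, the element $\Phi(m)$ is nilpotent, and the stabilizer $G_m$ is reductive.

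Let $E$ be the vector field of the $\star$-action. Since $\Phi(m)$ is nilpotent,
$$d\Phi(E_m)=2\Phi(m)=Y\Phi(m)$$
for some $Y\in\mathfrak g$. By reductivity we may take $Y$ to be $G_m$-fixed. The vector $\zeta=E_m-Ym$ is then $G_m$-fixed. It lies in $\ker d\Phi_m$, which is the symplectic orthogonal of $\mathfrak gm$.

The covector symplectically dual to $\zeta$ therefore extends to a $G$-invariant section of the conormal bundle of the closed orbit $Gm$. By complete reducibility, this section lifts to an invariant function $a$ in the ideal of the orbit. The Hamiltonian vector field of $a$ at $m$ is $\pm\zeta$. Hence
$$0=\{a,b\}(m)=\pm db(\zeta)=\pm db(E_m)=\pm k\,b(m).\qquad∎$$

### Proof of Theorem B

Choose a graded lattice $L\subset\mathfrak g$ with $f\in L^*$, and a lattice $\Lambda\subset W$. For large $n$, put
$$L_n=\gamma(p^{-n})\,p^{2n}L=\bigoplus_jp^{n(2-j)}(L\cap\mathfrak g_j),\qquad K_n=\exp L_n.$$
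Then $L_n^*=p^{-n}\star L^*$.

Fix a nonzero $\phi\in\omega$, and put $\phi_y=\omega(y,0)\phi$ for $y\in W$. These vectors span $\omega$, by irreducibility under the Heisenberg group. Let $\omega_n$ be the span of the $\phi_y$ with $y\in p^{-n}\Lambda$. It is finite-dimensional. Let $C_n$ be the image of $\pi^{K_n}\otimes\omega_n\otimes\sigma$ in the space of coinvariants
$$C=(\pi\otimes\omega\otimes\sigma)_{\widetilde R}.$$
Each $C_n$ is finite-dimensional. The two claims below show that $C=C_{n_0}$ for some $n_0$, which proves the theorem.

**Claim 1.** *Each element of $C$ lies in $C_n$ for all large $n$.*

Let $w\in\pi$. For large $n$ we have
$$K_n=\exp(L_n\cap\mathfrak g_{\ge2})\,\exp(L_n\cap\mathfrak g_{\le1}),$$
by the inverse function theorem applied to $p^{2n}L$. The second factor shrinks to the identity, so it eventually fixes $w$. The average of $w$ over the first factor, which is a group, is then $K_n$-fixed.

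The first factor acts trivially on $\omega\otimes\sigma$, because $f(L_n)\subset\mathcal O$. So averaging $w$ does not change the class in $C$ of any tensor $w\otimes\phi'\otimes u$. Since $\phi'\in\omega_n$ for large $n$, the claim follows.

**Claim 2.** *$C_n\subset C_{n-1}$ for all large $n$.*

Put $\mathcal B=L^*\times\Lambda$. The set $p\star\mathcal B$ is an open neighbourhood of $z_0$. By Lemma 7.1 and compactness, there are $\delta>0$ and a finite set $\Gamma\subset R(F)$ such that
$$z=(\xi,y)\in\mathcal Z(F)\cap\mathcal B,\ \Delta(\xi)\le\delta\quad\Longrightarrow\quad rz\in p\star\mathcal B\ \text{ for some }r\in\Gamma.\tag{7.1}$$
Choose $c$ large enough for Lemma 2.1, and so that $rp^cL^*\subset p\star L^*$ for all $r\in\Gamma$.

For large $n$,
$$\omega(\exp Y)\phi_y=\psi(\mu(y)(Y))\,\phi_y\qquad(Y\in\mathfrak r\cap p^{-c}L_n,\ y\in p^{-n}\Lambda).\tag{7.2}$$
To see this, conjugate the image of $Y$ in $\mathfrak{sp}(W)\oplus W\oplus F$ by $(-y,0)$. The result is
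$$(Y_0,\ Y_1+Y_0y,\ \mu(y)(Y)).$$
Its first two entries have size $O(|p|^{2n-c})$ and $O(|p|^{n-c})$, uniformly in $Y$ and $y$. So (7.2) follows from smoothness of $\phi$. For large $n$, the same elements $\exp Y$ act trivially on $\sigma$.

The space $C_n$ is spanned by the classes of tensors $w\otimes\phi_y\otimes u$, where $y\in p^{-n}\Lambda$ and $w$ has type $(p^{-c}L_n,\xi)$ with $\xi\in L_n^*$. Suppose such a class is nonzero. By (7.2),
$$\psi\big(\xi(Y)+\mu(y)(Y)\big)=1\qquad(Y\in\mathfrak r\cap p^{-c}L_n).$$
By (2.1), we can change $\xi$ modulo $p^cL_n^*$ so that $(\xi,y)\in\mathcal Z(F)$. Then $z=p^n\star(\xi,y)$ lies in $\mathcal Z(F)\cap\mathcal B$.

The translate of $w$ by a lift of $\gamma(p^n)$ has type $(p^{2n-c}L,\ p^{-2n}(p^n\star\xi))$. Lemma 2.1 therefore gives $\Delta(p^n\star\xi)\le\delta$. Take $r\in\Gamma$ as in (7.1), and put $r_n=\gamma(p^{-n})\,r\,\gamma(p^n)\in R(F)$. Since $r_n(p^{-n}\star z)=p^{-n}\star(rz)$, we get
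$$r_n(\xi+p^cL_n^*)\subset L_{n-1}^*,\qquad r_ny\in p^{1-n}\Lambda.$$

Lift $r_n$ to $\widetilde R$. The first inclusion shows that $\pi(r_n)w$ is $K_{n-1}$-fixed.

The $\widetilde H$-component $\tilde h$ of $r_n$ lies in a finite set independent of $n$. So $\omega(\tilde h)\phi\in\omega_{n-1}$ for large $n$. The vector $\omega(r_n)\phi_y$ is a scalar multiple of $\omega(r_ny,0)\,\omega(\tilde h)\phi$. By the second inclusion, it also lies in $\omega_{n-1}$.

Acting by $r_n$ does not change a class in $C$. So our class lies in $C_{n-1}$. This proves Claim 2 and Theorem B. ∎

The threshold $n_0$ depends on $\pi$ only through a lattice $L_0$ such that $\pi$ is generated by its $\exp L_0$-fixed vectors. So for all such $\pi$ the multiplicity is at most $\dim\pi^{K_{n_0}}\cdot\dim\omega_{n_0}\cdot\dim\sigma$.
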